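# Fusion of Kac Boundary Conditions in Logarithmic Minimal Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the lattice fusion rule of the logarithmic minimal models at the level of characters. The dense loop model is placed on a strip carrying any number of integrable $r$-type seams, on either side, with crossing parameter $0<\lambda<\pi/2$. We show that the whole low-lying spectrum of the Hamiltonian, and of the double-row transfer matrix, converges with multiplicities to a finite sum of Kac characters. The coefficients are $s\ell(2)$ tensor product multiplicities in both Kac labels. The result covers critical percolation and all later members of the principal series. With two or more seams the finite-size spectrum need not be real. The proof uses no self-adjointness and makes no assumption about Bethe roots or the zeros of eigenvalues.

## 1 Introduction

Pearce, Rasmussen and Zuber [1] constructed the logarithmic minimal models ${\cal LM}(p,p')$ as Temperley-Lieb (TL) loop models with integrable boundary conditions labelled by $(r,s)$. They gave numerical evidence that a strip with one such boundary has the Kac character $\chi_{r,s}$ as its conformal partition function. Following Cardy [2], they proposed that a strip with two such boundaries realizes the fusion product of the two representations. Their examples of fusion all have $r=1$. In that case the $s\ell(2)$ rule is already visible in the link states. Fusion in the label $r$ is different, since it can only emerge in the scaling limit.

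Rasmussen and Pearce [3] conjectured the fusion algebras on the basis of lattice numerics. Pearce, Tartaglia and Couvreur [4] determined numerically the Kac label produced by a seam of arbitrary width. Morin-Duchesne, Rasmussen and Ridout [5] obtained the fusion rule for Kac characters from a Verlinde-like formula in the continuum. Dubail, Jacobsen and Saleur [6] predicted the related spectrum of the two-boundary loop model. On the analytic side, critical dense polymers is solved [7], and the $(1,s)$ characters of percolation were derived from empirically observed patterns of zeros [8].

Rigorous results away from free fermions include reality and diagonalizability of the Hamiltonian without seams [9], finite-size corrections for particle-hole Bethe states of the periodic XXZ chain [10], and Gaussian free field limits of the six-vertex height function [11]. None of these determines the spectrum of a strip with seams.

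Here we prove the fusion rule for any number of seams and all $0<\lambda<\pi/2$. The theorem identifies every low-lying level and its multiplicity, and it excludes all others. The one-boundary predictions of [1] and [4], in this range of $\lambda$, are the case of a single seam.

Several ingredients are borrowed. Boundaries built from Verma modules were studied by Chernyak, Gainutdinov, Jacobsen and Saleur [12]. Lemma 1 extends a spectral equivalence of Nichols, Rittenberg and de Gier [13]. Inversion relations in a strip and the dilogarithm evaluation of $1/N$ terms go back to Klümper, Batchelor and Pearce and to Destri and de Vega [14]. The main work here is to prove the analytic properties that those methods assume, for every low-lying state of a non-Hermitian chain.

The paper is organized as follows. Section 2 describes the models and states the theorem. Section 3 reduces the problem to a six-vertex chain and derives its functional equations. In Section 4 we extract the free energies and show that low-lying eigenvalues have no zeros in a long rectangle. In Section 5 we prove that their finite-size corrections are quantized, using an integral evaluated in Appendix A. In Section 6 we find the multiplicities by continuation from the free-fermion point. Section 7 gives examples and Section 8 is a short discussion.

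## 2 Logarithmic Minimal Models with Several Seams

### 2.1 Spectral Data

We write $\beta=2\cos\lambda$, $\lambda'=\pi-\lambda$ and $\gamma=\pi/\lambda$. The model ${\cal LM}(p,p')$ has $\lambda=(p'-p)\pi/p'$, so $\lambda<\pi/2$ means $p'<2p$. The conformal data are $c=1-6\lambda^2/(\pi\lambda')$ and

$$\Delta_{r,s}-\frac c{24}=\frac{(\pi r-\lambda's)^2}{4\pi\lambda'}-\frac1{24},\qquad \chi_{r,s}(q)=q^{-c/24}\,\frac{q^{\Delta_{r,s}}-q^{\Delta_{-r,s}}}{(q)_\infty},\tag{2.1}$$

where $(q)_\infty=\prod_{k\ge1}(1-q^k)$. The $s\ell(2)$ tensor product multiplicities are defined by

$$\frac{\prod_{i=1}^n(x^{r_i}-x^{-r_i})}{(x-x^{-1})^{n-1}}=\sum_{r\ge1}{\cal N}^{\,r}_{r_1\dots r_n}(x^r-x^{-r}).\tag{2.2}$$

We say that a sequence of finite multisets in $\mathbb C$ *converges to* $\sum_h n_hq^h$ if the following holds for every real $E$ that is not the real part of an exponent. For large $N$, the elements with real part below $E$ can be matched bijectively with the exponents of real part below $E$, counted with multiplicity, with errors tending to zero.

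### 2.2 Double-Row Transfer Matrices and Hamiltonians

The face operator is $X(u)=[\sin(\lambda-u)I+\sin u\,e_j]/\sin\lambda$. The double-row transfer matrix $\boldsymbol D(u)$ of [1] has $N$ bulk columns, each with faces $X(u)$ and $X(\lambda-u)$. An $r$-type seam $(\rho,\xi)$ consists of $\rho-1$ fused columns with inhomogeneities $\xi+\lambda,\dots,\xi+(\rho-1)\lambda$. Where the fusion projector is singular, we use the diagrammatic fusion rule of [4, 5], which is continuous in $\lambda$.

We insert $n\ge1$ seams $(\rho_i,\xi_i)$, distributed in any way between the two sides, with

$$0<\xi_i<\pi,\qquad \xi_i+\rho_i\lambda\notin\pi\mathbb Z,\qquad r_i:=\rho_i-\Big\lfloor\frac{\xi_i+\rho_i\lambda}{\pi}\Big\rfloor .\tag{2.3}$$

The vacuum boundary is the trivial seam $\rho=1$ with $\xi<\pi-\lambda$. In the range $0<\xi<\pi-\rho\lambda$ used in [1] we have $r=\rho$. The choice of $\xi$ in [4] gives $r=\lceil\rho p/p'\rceil$.

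The matrix $\boldsymbol D(u)$ acts on link states with $s-1$ defects and no half-arc inside any one seam. We normalize it as in Section 3, so that $\boldsymbol D(0)=I$. Another normalization would only change the free energies. The Hamiltonian is ${\cal H}=-\frac12\sin\lambda\,\boldsymbol D'(0)$. With one seam on each side it is, up to a constant, $-\sum_je_j$ plus the boundary term of [1] at each end.

### 2.3 Fusion Rule

**Theorem 1.** *Let $0<\lambda<\pi/2$ and $0<u<\lambda$, and put $v_s=\gamma\sin\lambda$. Fix the seams and $s\ge1$, and let $N\to\infty$ with $N+\sum_i(\rho_i-1)\equiv s-1 \pmod 2$. With the $s$-independent free energies of Section 4.1, the two multisets*

$$\frac N{\pi v_s}\big(\operatorname{spec}{\cal H}-Nf_{bulk}-f_{bdy}\big),\qquad -\frac N{2\pi\sin\gamma u}\log\Big(e^{2Nf_{bulk}(u)+f_{bdy}(u)}\operatorname{spec}\boldsymbol D(u)\Big)$$

*both converge to*

$$Z(q)=\sum_{r\ge1}{\cal N}^{\,r}_{r_1\dots r_n}\,\chi_{r,s}(q).\tag{2.4}$$

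*Eigenvalues are counted with algebraic multiplicity, the logarithm is principal, and zero eigenvalues of $\boldsymbol D(u)$ are omitted.*

Now add $s$-type seams $s_1$ on the left and $s_2$ on the right. The transfer matrix is block triangular in the number of arcs joining these two seams. Its diagonal blocks have $s-1$ defects, with $s=|s_1-s_2|+1,\dots,s_1+s_2-1$ in steps of two. Theorem 1 therefore gives the following.

**Corollary.** *For $0<\lambda<\pi/2$, the conformal partition function with two Kac boundaries is*

$$Z_{(r_1,s_1)|(r_2,s_2)}(q)=\sum_{r,s\ge1}{\cal N}^{\,r}_{r_1r_2}\,{\cal N}^{\,s}_{s_1s_2}\,\chi_{r,s}(q).\tag{2.5}$$

## 3 Relation to Six-Vertex Model: Functional Equations

Throughout, $z=x+iy$ and $f^\pm(z)=f(z\pm i\lambda/2)$.

### 3.1 Six-Vertex Model

Let $[m]=\sin m\lambda/\sin\lambda$. For $k\in\mathbb C$, let $U_k$ have basis $v_0,v_1,\dots$, with $v_{-1}=0$ and

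$$S^zv_l=(\tfrac k2-l)v_l,\qquad S^+v_l=v_{l-1},\qquad S^-v_l=[l+1][k-l]\,v_{l+1}.$$

We call $l$ the level. For integer $\rho\ge1$, the vectors $v_0,\dots,v_{\rho-1}$ span a submodule $V_\rho\subset U_{\rho-1}$. The quotient is $U_{-\rho-1}$ with levels shifted by $\rho$. Set

$$L(z)=\begin{pmatrix}\sinh(z+i\lambda S^z)&i\sin\lambda\,S^-\\ i\sin\lambda\,S^+&\sinh(z-i\lambda S^z)\end{pmatrix},$$

$$K(z;b)=\operatorname{diag}\big(\sinh(ib+z-\tfrac{i\lambda}2),\ \sinh(ib-z+\tfrac{i\lambda}2)\big).$$

Sklyanin's transfer matrix [15] for $m$ sites with inhomogeneities $w_j$ is

$$\boldsymbol t(z)=\operatorname{tr}\,K(z+i\lambda;b_1)\,L_1(z-w_1)\cdots L_m(z-w_m)\,K(z;b_2)\,L_m(z+w_m)\cdots L_1(z+w_1).\tag{3.1}$$

We label a site $U_k$ with inhomogeneity $w$ by the pair $(b,b')$, where

$$ib=\tfrac{i\lambda}2(k+1)-w,\qquad ib'=\tfrac{i\lambda}2(k+1)+w.$$

Shifting $b$ or $b'$ by $\pi$ changes $\boldsymbol t$ only by a sign and a similarity.

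Let ${\cal C}_N(b_1,\dots,b_{2n})$ be the chain with $N$ sites $V_2$ at $w=0$, followed by the $n-1$ sites $(b_3,b_4),\dots,(b_{2n-1},b_{2n})$. Its subspace of total level $M$ is invariant and finite-dimensional. At level zero the eigenvalue is $a(z)+a(-z)$, where

$$a(z)=\frac{\sinh(2z+i\lambda)}{\sinh2z}\,\sinh^{2N}(z+\tfrac{i\lambda}2)\prod_{i=1}^{2n}\sinh(z+ib_i-\tfrac{i\lambda}2).\tag{3.2}$$

We also put $\theta=\sum_ib_i-(n-1)\lambda$.

We use the following standard algebraic facts [15–17].

- The $\boldsymbol t(z)$ commute and are polynomials in $\cosh2z$.
- They equal the scalar $a(z)$ at $z=i\lambda/2$ and at $z=i(\lambda+\pi)/2$.
- Their spectrum does not depend on the order of the sites, and crossing symmetry exchanges the two ends.
- A string of $\rho-1$ sites $V_2$, spaced by $i\lambda$, fuses to one site $V_\rho$, up to a scalar factor in $L$.

### 3.2 Reduction of the Loop Model

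Let $b^+_{2i-1},b^+_{2i}\in(0,\pi)$ be congruent to $\xi_i+\rho_i\lambda$ and $-\xi_i$ modulo $\pi$, and let $b_j^-=\pi-b_j^+$. For $\varepsilon\in\{\pm1\}^n$, let $b^\varepsilon$ use the sign $\varepsilon_i$ in the $i$th pair, and define $M^\varepsilon$ by the second of the relations

$$b^\varepsilon_{2i-1}+b^\varepsilon_{2i}=\pi+\varepsilon_i(\pi r_i-\lambda'\rho_i),\qquad N-2M^\varepsilon=s-1+n-\sum_i\varepsilon_i\rho_i .\tag{3.3}$$

The first relation follows from (2.3). We regard a spectrum as a formal sum of the normalized eigenvalues $T(i\lambda/2-iu)/T(i\lambda/2)$ of $\boldsymbol t$.

**Lemma 1.** $\displaystyle\operatorname{spec}\boldsymbol D=\sum_\varepsilon\varepsilon_1\cdots\varepsilon_n\,\operatorname{spec}\big({\cal C}_N(b^\varepsilon)\text{ at level }M^\varepsilon\big)$.

*Proof.* By continuity we may take $\lambda/\pi$ irrational. The loop model is then the $U_q(s\ell_2)$-invariant chain restricted to highest-weight vectors [18]. This chain is (3.1) with boundary parameters $(\lambda+iR,-iR)$, in the limit $R\to\infty$ after rescaling. The $i$th seam is a site $V_{\rho_i}$ at $w=i(\xi_i+\rho_i\lambda/2)$. The spectrum on highest-weight vectors of level $M$ is the spectrum at level $M$ minus that at level $M-1$.

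Replace each $V_{\rho_i}$ by $U_{\rho_i-1}$ minus its quotient. This gives the signed sum over $\varepsilon$, with sites $(b^\varepsilon_{2i-1},b^\varepsilon_{2i})$ and levels $M^\varepsilon$. It remains to trade one of these sites for the two boundary matrices.

Consider the matrix $L(z-w)K(z;b_2)L(z+w)$ for a site $(b_3,b_4)$. Put $\zeta=z-i\lambda/2$, $c_j=ib_j$ and $\eta=i\lambda$. Multiplying out, its diagonal entries act on $v_l$ as $A_l(\zeta)$ and $A_{l+1}(-\zeta)$, where

$$A_l(\zeta)=\prod_{j=2}^4\sinh(\zeta+c_j)-\sinh2\zeta\,\sinh l\eta\,\sinh(\zeta+c_2+c_3+c_4-l\eta).$$

Its off-diagonal entries are $\sinh2\zeta$ times $z$-independent operators that shift $l$ by $\pm1$. The product of their matrix elements between $v_{l-1}$ and $v_l$ is

$$\sinh^22\zeta\,\sinh l\eta\prod_{2\le i<j\le4}\sinh(c_i+c_j-l\eta).$$

These expressions are symmetric in $b_2,b_3,b_4$. For generic parameters, a permutation of them therefore acts by a $z$-independent diagonal similarity. By reordering sites, crossing and continuity, the spectrum is unchanged when the two boundary parameters are exchanged with the two parameters of a site.

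Make this exchange at finite $R$, and put the new site $(\lambda+iR,-iR)$ next to the right boundary. As $R\to\infty$ its inhomogeneity tends to infinity, and $L(z-w)KL(z+w)\sim-\frac14e^{2w}K$. The site decouples. The spectrum at level $M$ becomes the sum of the spectra of ${\cal C}_N(b^\varepsilon)$ at levels $M,M-1,\dots$. Subtracting level $M-1$ proves the lemma. ∎

### 3.3 Inversion and Baxter Relations

From now on we study ${\cal C}_N(b)$ with $N-2M$ fixed. The parameters range over a compact set

$${\cal K}:\qquad\lambda_0\le\lambda\le\tfrac\pi2,\qquad\delta_0\le\operatorname{Re}b_i\le\pi-\delta_0,\qquad|\operatorname{Im}b_i|\le1,$$

with $\lambda_0,\delta_0>0$. Positive constants $c,C$ are uniform on ${\cal K}$ and in $N$. Let $\Pi_b(z)=\sinh(z+ib)\sinh(z-ib)$ and

$$\Phi_1=\sinh(2z+2i\lambda)\sinh(2z-2i\lambda)\prod_i\Pi_{b_i},$$

$$\Phi=a(z+\tfrac{i\lambda}2)\,a(-z+\tfrac{i\lambda}2)=\frac{\Phi_1\,\Pi_\lambda^{2N}}{\sinh(2z+i\lambda)\sinh(2z-i\lambda)}.$$

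**Lemma 2.** *Every eigenvalue $T$ satisfies*

$$|T(x\pm i\lambda/2)|\le C\,|\sinh(x+i\lambda)|^{2N}\cosh^{2n}x.\tag{3.4}$$

*Moreover $T^+T^-=\Phi\,(1+Y)$ with $Y=U/\Phi_1$, where $U$ is analytic for $|y|\le\lambda/2$ and*

$$|U(z)|\le C\,|\tanh(\gamma z/2)|^{2N}\,|\cosh z|^{4n+4}.\tag{3.5}$$

*Proof.* On $y=\lambda/2$, each bulk operator $L(z)$ is $|\sinh(x+i\lambda)|$ times a unitary. The remaining $2n$ factors in (3.1) have norm at most $C\cosh x$. For the sites $U_k$ we use the $\ell^2$ norm, noting that the matrix elements are bounded in $l$ because $\lambda$ is real. This and evenness give (3.4).

The fusion identity [16] reads

$$\boldsymbol t^+\boldsymbol t^-=\Phi+\frac{\tilde{\boldsymbol t}}{\sinh(2z+i\lambda)\sinh(2z-i\lambda)}.$$

Here $\tilde{\boldsymbol t}$ is a trace of the form (3.1) over the symmetric square of the auxiliary space. Each $L$ is replaced by the product of $L^-$ and $L^+$, and each $K$ by a diagonal matrix of size $O(e^{4|x|})$.

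Use the basis $\uparrow\uparrow,\ \beta^{-1/2}(\uparrow\downarrow+\downarrow\uparrow),\ \downarrow\downarrow$. Before the rescaling by $\beta^{-1/2}$, the entries leading from the middle vector to the outer ones contain a factor $\beta$. The fused operators at the sites $U_k$ are therefore $O(e^{2|x|})$, uniformly as $\beta\to0$.

At a bulk site the fused operator is $\sinh z$ times the spin-1 operator $L(z)$. On $y=\lambda/2$ the latter consists of $1\times1$ blocks $\sinh(x+3i\lambda/2)$ and $2\times2$ blocks with diagonal entries $\sinh(x\pm i\lambda/2)$ and off-diagonal entries $i\sqrt\beta\sin\lambda$. Since $\sin^2\frac\lambda2+\beta\sin^2\lambda=\sin^2\frac{3\lambda}2$, it is $|\sinh(x+3i\lambda/2)|$ times a unitary.

Let $U$ be the eigenvalue of $\tilde{\boldsymbol t}/\Pi_\lambda^{2N}$. It is even, has a zero of order at least $2N$ at the origin, and is bounded by $C\cosh^{4n+4}x$ on $y=\pm\lambda/2$. On these lines $|\tanh(\gamma z/2)|=1$, so (3.5) follows from the Phragmén–Lindelöf principle. ∎

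**Lemma 3.** *If $\lambda/\pi$ is irrational and $\operatorname{Im}\theta\ne0$, then for every eigenvalue at level $M$ there is a polynomial $Q$ of degree $M$ in $\cosh2z$ with*

$$T(z)Q(z)=a(z)Q(z-i\lambda)+a(-z)Q(z+i\lambda).\tag{3.6}$$

*Proof.* First take $m$ sites $V_2$ with generic inhomogeneities, and the corresponding function $a$. The fusion identity gives $T^+T^-=\Phi$ at $z=w_j$. Hence (3.6) at the two points $w_j\pm i\lambda/2$ is a single linear condition on $Q$. Some nonzero $Q$ of degree at most $m$ satisfies all $m$ conditions.

The difference of the two sides of (3.6) is a polynomial in $\cosh 2z$ of degree at most $2m+1$. It vanishes at these $2m$ points, and also at $i\lambda/2$ and $i(\lambda+\pi)/2$. It is therefore zero.

In general, (3.1) gives $T\sim2\cos\big(\theta+\lambda(N-2M)\big)(e^z/2)^{2N+2n}$ as $x\to+\infty$, with $N$ replaced by $m$ and $n=1$ in the case just treated. Under our hypotheses, comparison with (3.6) forces any nonzero polynomial solution to have degree exactly $M$.

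Finally, (3.6) is a linear system for the $M+1$ coefficients of $Q$, whose entries are eigenvalues of commuting operators. It has a nonzero solution for every $T$ exactly when its maximal minors are nilpotent operators. This is a polynomial identity in the exponentiated parameters. It thus holds for all inhomogeneities, and by fusion for sites $U_k$ with integer $k\ge M$. The numbers $e^{i\lambda k/2}$ with such $k$ form an infinite set, so it holds for all $k$. ∎

## 4 Bulk and Boundary Free Energies

### 4.1 Solution of the Inversion Relation

Let $\sigma(z)=1/(2\lambda\cosh\gamma z)$. For $|y|<\lambda/2$ define

$$\kappa=\exp(\sigma*\log\Phi)=\kappa_{bulk}\,\kappa_{bdy},\qquad\kappa_{bulk}=\exp(2N\,\sigma*\log\Pi_\lambda),$$

where the convolution is along the real line. The free energies are defined by

$$\frac{\kappa(i\lambda/2-iu)}{\kappa(i\lambda/2)}=e^{-2Nf_{bulk}(u)-f_{bdy}(u)},\qquad f_{bulk}=\sin\lambda\,f_{bulk}'(0),\qquad f_{bdy}=\tfrac12\sin\lambda\,f'_{bdy}(0).$$

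They are unchanged by $b_i\to\pi-b_i$, so all the terms in Lemma 1 share them.

The function $\kappa$ is even and satisfies $\kappa^+\kappa^-=\Phi$ and $\kappa(i\lambda/2)=(-1)^{N+n}a(i\lambda/2)$. For $\lambda<\pi/2$ it is analytic and zero-free on the closed strip. Continuing by the inversion relation, there is a constant $x_0$ such that

$$\kappa_{bdy}(z)=(e^z/2)^{2n}\big(1+O(e^{-x})\big),\qquad x\ge x_0,\quad|y|\le\lambda.\tag{4.1}$$

The only degeneration on ${\cal K}$ comes from the zeros $\pm i\lambda_*$ of $\Phi$, where $\lambda_*=\pi/2-\lambda$. For small $\lambda_*$ we factor $\sinh^2\gamma z+\sin^2\gamma\lambda_*$ out of $\Phi$. This shows that $\kappa_{bdy}$ is $\cosh\gamma z+\sin\gamma\lambda_*$ times a function that is zero-free near the closed strip and continuous up to $\lambda=\pi/2$. Since $a$ also vanishes at $i\lambda/2+i\lambda_*$, the ratio $\kappa/a$ is regular near $i\lambda/2$, including at $\lambda=\pi/2$.

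Set $\tau=(-1)^{N+n}T/\kappa$, so that $\tau(i\lambda/2)=1$ and $\tau^+\tau^-=1+Y$. The rescaled eigenvalues in Theorem 1 are

$${\cal E}=\frac N{2\pi\gamma}\,\partial_y\log\tau(iy)\Big|_{y=\lambda/2},\qquad{\cal E}(u)=-\frac{N\log\tau(i\lambda/2-iu)}{2\pi\sin\gamma u}.\tag{4.2}$$

The numbers ${\cal E}$ are the eigenvalues of $N(H-E_N)/(\pi v_s)$. Here $H$ and $E_N$ are $\frac12\sin\lambda\,\partial_y$ of $\log(\boldsymbol t/a)$ and $\log(\kappa/a)$ at $i\lambda/2$. Differentiating (3.1) gives

$$H=\sum_{j<N}\Big[\sigma_j^+\sigma_{j+1}^-+\sigma_j^-\sigma_{j+1}^+-\cos\lambda\,(n_j-n_{j+1})^2\Big]-\sin\lambda\cot b_1\,n_1+\tfrac i2\sin\lambda\,\widehat K'(\tfrac{i\lambda}2).\tag{4.3}$$

In this formula $n_j$ is the level at site $j$. The operator $\widehat K$ is $K(z;b_2)$ dressed by the sites $U_k$, acting on site $N$ and normalized to be $1$ at level zero. For fixed $N$, the multiset of values ${\cal E}$ is thus continuous on all of ${\cal K}$.

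### 4.2 Low-Lying Eigenvalues

Let $\Lambda(x)=N/\cosh\gamma x$. Constants may now also depend on an energy cutoff $E$.

**Lemma 4.** *Let $\lambda<\pi/2$ and let $N$ be large. Every eigenvalue has $\operatorname{Re}{\cal E}\ge-C$. If $\operatorname{Re}{\cal E}\le E$, there is $x_*=\gamma^{-1}\log N-O(1)$ such that:*

1. *$\tau$ has no zeros in $|x|\le x_*$, $|y|\le\lambda/2$, and $\log\tau$ is bounded there on each strictly narrower strip;*
2. *for $x_0\le x\le x_*$ and $|y|\le3\lambda/4$,*
$$\log\tau(z)=-\frac{\pi{\cal E}}N\,e^{\gamma z}+O\big(\Lambda(x)^{-3}+N^{-1}e^{-\gamma x}\big);\tag{4.4}$$
3. *$|{\cal E}|\le C$, and ${\cal E}(u)={\cal E}+O(N^{-2})$ for fixed $u$.*

*For fixed $\lambda$ and $u$, the same conclusions follow from $\operatorname{Re}{\cal E}(u)\le E$.*

*Proof.* **The energy inequality.** Apply the Poisson–Jensen formula to $\tau$ in the strip $|y|\le\lambda/2$. Because $\tau$ is even, on the imaginary axis the boundary values enter only through $|\tau^+\tau^-|$:

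$$\log|\tau(iy)|=\int_0^\infty2\operatorname{Re}\sigma(x-iy)\,\log|1+Y(x)|\,dx-\sum_\zeta G(iy,\zeta).\tag{4.5}$$

Here $G\ge0$ is the Green function of the strip and $\zeta$ runs over the zeros. The derivative at $y=\lambda/2$ is

$$\frac{2\pi\gamma}N\operatorname{Re}{\cal E}=\sum_\zeta W(\zeta)-\frac\gamma\lambda\int_0^\infty\frac{\cosh\gamma x}{\sinh^2\gamma x}\log|1+Y(x)|\,dx,$$

$$W(\zeta)=\frac{2\gamma\operatorname{Re}e^{\gamma\zeta}}{|e^{\gamma\zeta}-i|^2}\ \ge\ c\,e^{-\gamma|\operatorname{Re}\zeta|}\cos(\gamma\operatorname{Im}\zeta).$$

By (3.5), $|Y(x)|\le C\tanh^{2N-2}(\gamma x/2)$ on the real line. The positive part of the integral is therefore $O(1/N)$. This proves the lower bound. If $\operatorname{Re}{\cal E}\le E$, it also gives

$$\sum_\zeta W(\zeta)+\int_0^\infty e^{-\gamma x}\log^-|1+Y(x)|\,dx\le\frac CN,\tag{4.6}$$

where $\log^-=\max(0,-\log)$.

**Absence of zeros.** Fix a small $\delta>0$. Define $x_1>0$ by $\Lambda(x_1)=\Lambda_0$, a large constant. Suppose $\zeta$ is a zero with $|\operatorname{Re}\zeta|\le x_1$. If $|\operatorname{Im}\zeta|\le\lambda/2-\delta$, then $W(\zeta)\ge c\Lambda_0/N$, contradicting (4.6).

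Otherwise, by evenness, we may write $\zeta=z+i\lambda/2$ with $-\delta<y\le0$. Then $\Phi_1(z)+U(z)=0$. For $|y|\le\delta$ we have

$$|\Phi_1|\ge c\,|\cosh z|^{4n+4}\min(1,|z^2+\lambda_*^2|),\qquad|\tanh(\gamma z/2)|^{2N}\le e^{-2\Lambda(x)\cos\gamma y}.$$

With (3.5), these exclude $|z|\ge4\delta$. For $|z|<4\delta$ they force $|z^2+\lambda_*^2|\le|z|^2/10$. Then $|y|\ge|z|/2$ and $W(\zeta)\ge c$, which again contradicts (4.6).

So $\log\tau$ is analytic and even on the rectangle $|x|\le x_1$, $|y|\le\lambda/2$. We choose it to vanish at $\pm i\lambda/2$. It then satisfies

$$(\log\tau)^++(\log\tau)^-=\log(1+Y)\tag{4.7}$$

with the principal logarithm on the right.

**Bounds near the ends.** By (3.4) and the Phragmén–Lindelöf principle, $|\tau|\le C$ for $|x|\ge x_0$. On the boundary lines, $|\tau|\le C(1+1/|x|)$. We also have

$$\log^-|\tau^\pm|\le\log^-|1+Y|+\log^+|\tau^\mp|.$$

Apply the Poisson–Jensen formula at a point with $x_1-4\le x\le x_1-1$. The zeros and the boundary points with real part outside $[-x_1,x_1]$ contribute at most $C$ plus $Ce^{\gamma x}$ times the left side of (4.6). The other boundary points contribute $O(1)$. Hence $\log|\tau|$ is bounded at such points.

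Equation (4.7) extends this bound beyond the boundary lines, so the derivative of $\log\tau$ is bounded near $x=x_1-2$. Using (4.7) once more, $\log\tau$ itself is bounded there.

**The expansion.** Cauchy's formula with kernel $\gamma/\sinh\gamma(\zeta-z)$ on the rectangle $|x|\le x_1-2$ now gives

$$\log\tau(z)=\int_{|x'|\le x_1-2}\sigma(z-x')\log(1+Y(x'))\,dx'+\sum_{k\text{ odd}}V_k\cosh k\gamma z,\qquad|V_k|\le Ce^{-k\gamma(x_1-2)}.$$

The series comes from the vertical sides. Take $x_*=x_1-3$, so that statement 1 follows. For $|x'|\ge x_0$ and $|\operatorname{Im}x'|\le\lambda/3$, the function $\log(1+Y)$ is analytic and $O(e^{-c\Lambda})$. The contour can therefore be shifted to reach $|y|\le3\lambda/4$.

Put $\alpha=\frac12V_1+\lambda^{-1}\int_0^{x_1-2}e^{-\gamma x'}\log(1+Y)\,dx'$, which is $O(1/N)$. Expanding $\sigma$ for $x'>x+1$ gives (4.4) with $\alpha$ in place of $-\pi{\cal E}/N$. On the imaginary axis the same expansion gives $\log\tau(iy)=2\alpha\cos\gamma y+O(N^{-3})$, and this may be differentiated at $y=\lambda/2$. Thus ${\cal E}=-N\alpha/\pi+O(N^{-2})$, which proves statements 2 and 3.

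If instead $\operatorname{Re}{\cal E}(u)\le E$, then (4.5) gives (4.6) with $W$ replaced by its displayed lower bound. For fixed $\lambda$ we take $\delta<\lambda_*/10$, so the case $|z|<4\delta$ cannot occur. The rest of the proof is unchanged. ∎

## 5 Finite-Size Corrections

For $l\in\mathbb Z$ define

$$\varphi_l=\theta-\lambda'(N-2M)-\pi(n+2l),\qquad h_l=\frac{\varphi_l^2}{4\pi\lambda'}-\frac1{24}.\tag{5.1}$$

**Proposition 5.** *As $N\to\infty$, uniformly on ${\cal K}$, every ${\cal E}$ with $\operatorname{Re}{\cal E}\le E$ lies within $o(1)$ of $h_l+k$ for some integers $l,k$ bounded by $C$.*

By continuity at fixed $N$, it suffices to prove this on the dense subset of ${\cal K}$ where $\lambda/\pi$ is irrational and $\operatorname{Im}\theta\ne0$. There Lemmas 3 and 4 both apply.

### 5.1 Growth of the Baxter Polynomial

For $0<y<\pi$ let $\psi=2N\,\sigma*\log\sinh$, with $\log\sinh z\approx z-\log2$ at $+\infty$. This function continues to $-\lambda/2<y<\pi+\lambda/2$, and to all $y$ off the imaginary axis. Using $(\sigma*f)^++(\sigma*f)^-=f$ and the jump of the logarithm across the real line, we find

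$$\begin{aligned}&\psi^++\psi^-=2N\log\sinh z,\\&\psi(z+i\lambda')-\psi(z)+2N\log\sinh(z+\tfrac{i\lambda}2)=\log\kappa_{bulk}(z)+i\pi N,\\&J(z):=\psi(z+i\pi)-\psi(z)=i\pi N-4iN\arctan e^{-\gamma z}.\end{aligned}\tag{5.2}$$

In particular $J'=4\pi iN\sigma$, and $\operatorname{Re}J\le-2\Lambda(x)\sin\gamma y$ for $0\le y<\lambda/2$. In terms of $F=Qe^{-\psi}$, equation (3.6) becomes

$$F(z)=A(z)F(z+i\lambda')+A(-z)e^{J(z)}F(z+i\lambda),\qquad A=\frac{(-1)^n\,a(z)}{\sinh^{2N}(z+\frac{i\lambda}2)\,\kappa_{bdy}\,\tau}.\tag{5.3}$$

By (4.1),

$$A(\pm z)=(-1)^ne^{\pm i\theta}\,\tau(z)^{-1}\big(1+O(e^{-x})\big),\qquad x_0\le x\le x_*.\tag{5.4}$$

For $0<y<\lambda/2$ and large $\Lambda$, the last term of (5.3) is very small. So $F$ nearly lives on a cylinder of circumference $\lambda'$, and we can apply the maximum principle there.

**Lemma 6.** *Let $m(x)=\log\max_{0\le y\le\pi}|F(x+iy)|$. There is $x_2=x_*-O(1)$ such that*

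$$|m(x)-m(x')|\le C(1+|x-x'|)\qquad\text{for }x,x'\in[x_0,x_2-1].$$

*Proof.* **Gluing.** Choose a band $|y-y_0|\le2\delta$ inside $\lambda/4<y<\lambda/2$, at distance at least $\delta$ from the zeros of $a$ and from $y=\lambda/2$. The number $\delta>0$ can be taken uniform on ${\cal K}$. By Lemma 4, $\log A$ is bounded on this band for $|x|\le x_*$. Define

$$\Theta(z)=\frac1{2i\lambda'}\int_{-x_*+iy_0}^{x_*+iy_0}\coth\frac{\pi(\zeta-z)}{\lambda'}\,\log A(\zeta)\,d\zeta,\qquad y_0<y<y_0+\lambda'.$$

It continues to the rectangle ${\cal R}$ given by $|x|\le x_2$ and $y_0-\delta\le y\le y_0+\lambda'+\delta$. There $\Theta'$ is bounded and $\Theta(z)-\Theta(z+i\lambda')=\log A(z)$.

Put $F_1=Fe^{-\Theta}$, and let $B(x)$ be the maximum of $|F_1|$ on the vertical section of ${\cal R}$ at $x$. Since $\lambda\le\lambda'$, equation (5.3) gives

$$|F_1(z)-F_1(z+i\lambda')|\le Ce^{-c\Lambda(x)}B(x),\qquad|y-y_0|\le\delta.$$

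Interpolate between $F_1(z)$ and $F_1(z+i\lambda')$ with a smooth cutoff in $y$. The result is an $i\lambda'$-periodic function $F_2$. Both $|\bar\partial F_2|$ and $\big|\max_y|F_2|-B(x)\big|$ are at most $Ce^{-c\Lambda(x)}B(x)$.

**Convexity.** Take an interval in $[-x_2,x_2]$ and a real number $\mu$. Let $B_\mu$ be the maximum of $e^{-\mu x}B(x)$ on the interval. With $\omega_0=2\pi/\lambda'$ and $j=\lfloor\mu/\omega_0\rfloor$, the periodic Cauchy kernel

$$\frac{\omega_0\,e^{(j+1)\omega_0z}}{e^{\omega_0z}-1}$$

is bounded by $Ce^{\mu x}(1+1/|z|)$, where $|z|$ is measured on the cylinder. Let $F_3$ be the Cauchy transform of $\bar\partial F_2$ over the interval with this kernel. Then

$$e^{-\mu x}|F_3|\le Ce^{-c\Lambda(x_2)}B_\mu\le B_\mu/10,$$

provided the constant $x_*-x_2$ is large enough. The function $F_2-F_3$ is holomorphic on the cylinder. By the maximum principle, $B_\mu$ is at most twice the larger endpoint value of $e^{-\mu x}B(x)$. Since $\mu$ is arbitrary, $\log B$ is convex on $[-x_2,x_2]$ up to an additive error $\log2$.

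**Slopes at the ends.** For $x_0\le|x|\le x_2$, use (5.3) for $0\le y\le y_0$, and use it divided by $e^J$ for $y_0-\lambda\le y\le0$. This bounds $F$ on the parts of the segment $0\le y\le\pi$ outside ${\cal R}$ by its values inside. Hence

$$m(x)=\log B(x)+\operatorname{Re}\Theta(x+iy_0)+O(1).$$

Now consider

$$\log|Q(z)|-2N\int_{-\infty}^{x_2-2}\sigma(x')\log|\sinh(z-x')|\,dx'.$$

For $x>x_2-2$ this is subharmonic and $i\pi$-periodic, so its maximum over $y$ is convex in $x$. Its asymptotic slope is $2M-N+O(\Lambda(x_2))=O(1)$. For $x_2-1\le x\le x_2$ it differs from $\log|F|$ by $O(1)$. Therefore $m(x_2)\le m(x_2-1)+C$. The same bound holds at the left end because $m$ is even.

Approximate convexity and these two bounds give $|\log B(x)-\log B(x')|\le C(1+|x-x'|)$ on $[1-x_2,x_2-1]$. Since $\Theta'$ is bounded, the lemma follows. ∎

### 5.2 Quantization of the Energies

*Proof of Proposition 5.* It suffices to show that every sequence of such eigenvalues with $N\to\infty$ has a subsequence with the stated property. We may assume that the parameters converge.

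**A line on which $Q$ is known.** Put $X_0=\log N/(\gamma+\frac12)$. By Lemma 6, a subsequence of $e^{-m(X_0)}F(X_0+z)$ converges on $0<y<\pi$ to a function $F_\infty$ with $|F_\infty|\le Ce^{C|x|}$. The limit is nonzero, because $F$ attains a fixed fraction of its maximum inside ${\cal R}$. By (5.3) and (5.4),

$$F_\infty(z)=(-1)^ne^{i\theta}F_\infty(z+i\lambda').$$

Its Fourier series is thus a finite sum of exponentials $e^{\nu_lz}$, where

$$\nu_l=\frac{\pi(n+2l)-\theta}{\lambda'},\qquad|l|\le C.$$

The term with the largest $l$ dominates as $x\to+\infty$. Choose $X$ with $X-X_0\to\infty$ sufficiently slowly. Then

$$F(z)=c_N\,e^{\nu_lz}\,(1+o(1))\tag{5.5}$$

uniformly for $z-X$ in compact subsets of $0<y<\pi$. From here on $\nu_l$ is evaluated at the current parameters. We write $\Lambda=\Lambda(X)$. It is a positive power of $N$ up to a factor $N^{o(1)}$, and $\Lambda e^{-X}\to0$.

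Near $x=X$, consider three functions:

- $a(z)Q(z-i\lambda)/T(z)$ for $|y|\le\lambda/2$;
- $Q(z)$ for $\lambda/4\le y\le\pi-\lambda/4$;
- $a(-z)Q(z+i\lambda)/T(z)$ for $|y-\pi|\le\lambda/2$.

By (5.3)–(5.5), each equals $c_Ne^{\psi+\nu_lz}(1+o(1))$. On the overlaps they agree up to relative errors smaller than every power of $N$. We glue their logarithms smoothly and write the result as

$$\log c_N+\psi(z)+\nu_lz+\omega(z),\qquad\|\omega\|_{C^1}=o(1).\tag{5.6}$$

By (5.4), up to $O(e^{-X})$, the difference $\omega(z+i\lambda')-\omega(z)$ equals $\log\tau(z)$ for $0\le y\le\lambda/2$. For $\lambda/2\le y\le\lambda$ it equals $-\log\tau(z-i\lambda)$ to the same accuracy. So (4.4) gives

$$\omega(z+i\lambda')-\omega(z)=-\frac{\pi{\cal E}}N\,e^{\gamma z}+o(1/\Lambda),\qquad0\le y\le\lambda.\tag{5.7}$$

The ratio of the two terms on the right of (3.6) has a phase that moves at a rate of order $\Lambda$ along the real axis. We shift $X$ by $O(1/\Lambda)$ to make this ratio positive at $z=X$. Then $Q$ has no zeros on the line $x=X$.

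**The product of the Bethe equations.** Let $R$ be the number of zeros of $Q$ with $x>X$, counted modulo $i\pi$ and with multiplicity. On the line $x=X$, the function $\ell=\log Q-2(M-R)z$ is periodic. Up to a constant, $\ell=\ell_++\ell_-$, where

$$\ell_+=\sum_{\operatorname{Re}\zeta>X}\log(1-e^{2(z-\zeta)}),\qquad\ell_-=\sum_{\operatorname{Re}\zeta<X}\log(1-e^{2(\zeta-z)}),$$

and the sums run over the zeros of $Q$.

Let $\zeta$ be a zero to the right of the line. Then $Q(\zeta\pm i\lambda)\ne0$, since otherwise (3.6) would produce infinitely many zeros $\zeta+ij\lambda$ modulo $i\pi$. Hence

$$\frac{a(-\zeta)\,Q(\zeta+i\lambda)}{a(\zeta)\,Q(\zeta-i\lambda)}=-1.$$

Multiply these $R$ equations. The factors that couple two zeros on the right multiply to $(-1)^R$ by antisymmetry. For the remaining factors we use

$$\frac{a(-z)}{a(z)}=e^{-2i(N\lambda+\theta)+g(z)+O(e^{-2x})},\qquad g(z)=2N\log\frac{1-e^{-2z+i\lambda}}{1-e^{-2z-i\lambda}}.$$

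We obtain

$$2iR\big(\lambda(2M-R-N)-\theta\big)+\sum_{\operatorname{Re}\zeta>X}\big[g(\zeta)+\ell_-(\zeta+i\lambda)-\ell_-(\zeta-i\lambda)\big]\in2\pi i\mathbb Z+O(Re^{-2X}).$$

By residues and an integration by parts, the sum equals $-I/(2\pi i)$, where

$$I=\int_X^{X+i\pi}\big(g(z)+\ell(z+i\lambda)\big)\,d\ell(z).$$

Appendix A shows that $R=O(\Lambda)$ and

$$I=\frac{\pi^2}6-\pi\lambda'\mu^2+4\pi^2{\cal E}+o(1),\qquad\mu=N-2M+2R+\nu_l=2R-\frac{\varphi_l}{\lambda'}.\tag{5.8}$$

Dividing by $2\pi i$ gives

$$\frac R\pi\big(\lambda(2M-R-N)-\theta\big)-\frac{\lambda'\mu^2}{4\pi}+\frac1{24}+{\cal E}\in\mathbb Z+o(1).$$

By (5.1), the terms containing $R$ add up to the integer $-R^2-R(N-2M+n+2l)$. What remains is ${\cal E}-h_l\in\mathbb Z+o(1)$. This integer is bounded because $|{\cal E}|\le C$. ∎

## 6 Strip Partition Functions

**Theorem 2.** *Let $0<\lambda<\pi/2$ and $b_i\in(0,\pi)$, and fix $N-2M$. The values ${\cal E}$ for ${\cal C}_N(b)$ at level $M$ converge to*

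$$\frac1{(q)_\infty}\sum_{l\ge0}\binom{l+n-2}l\,q^{h_l},\tag{6.1}$$

*where only $l=0$ occurs if $n=1$. The same holds for the values ${\cal E}(u)$.*

We first establish (6.1) at one complex point of ${\cal K}$, and then continue.

### 6.1 Free-Fermion Point

Take $\lambda=\pi/2$ and $b_2=\pi/2+t$ with $t=(1+i)/100$. Take all other $b_i$ equal to $\pi/2$. Each of the $n-1$ extra sites is then $U_1$ with $w=0$.

Since $[2]=0$, this module has a filtration with two-dimensional subquotients spanned by $v_{2j},v_{2j+1}$. On each of them, $L$ is the spin-$\frac12$ operator up to a sign and a conjugation. Each extra site therefore acts as one more bulk site, with its level shifted by $2j$.

Put $N'=N+n$. By (4.3), the spectrum of $H$ at level $M$ is a union over $l\ge0$, with multiplicity $\binom{l+n-2}l$. The $l$th part is the spectrum with $M'=M-2l$ particles of the XX chain on $N'-1$ sites, with potential $\tan t$ on the last site.

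After a Jordan–Wigner transformation, the one-particle energies are $-2\cos\alpha_m$, where

$$\sin N'\alpha+\tan t\,\sin(N'-1)\alpha=0.\tag{6.2}$$

The solutions satisfy

$$N'\alpha_m=\pi m+\frac1{2i}\log\frac{1+e^{i\alpha_m}\tan t}{1+e^{-i\alpha_m}\tan t},\qquad m=1,\dots,N'-1.$$

For bounded $m-N'/2$, the rescaled one-particle energy is $m-N'/2+t/\pi+o(1)$. In general, its real part grows in modulus at least linearly with $|m-N'/2|$.

Let ${\cal F}=\{m:\operatorname{Re}\cos\alpha_m>0\}$ be the Fermi sea. Put $\varrho=|{\cal F}|-(N'-1)/2+t/\pi$, so that $|\operatorname{Re}\varrho|<\frac12$. We must compute the rescaled energy ${\cal E}_0$ of the sea relative to $E_N$.

The zeros of $a(z)+a(-z)$ are at $\cosh2z=0$ and $\cosh2z=1/\cos\alpha_m$. To see this, substitute $\sinh(z+i\pi/4)/\sinh(z-i\pi/4)=-e^{-i\alpha}$, which turns the equation into (6.2). Define

$$T_*(z)=\big(a(z)+a(-z)\big)\prod_{m\in{\cal F}}\frac{1+\cos\alpha_m\cosh2z}{1-\cos\alpha_m\cosh2z}.$$

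At $i\pi/4$ we have $\frac12\partial_y\log(T_*/a)=-2\sum_{\cal F}\cos\alpha_m$. So ${\cal E}_0$ is given by (4.2) with $\tau_*=(-1)^{N+n}T_*/\kappa$.

The function $\tau_*$ is zero-free in the closed strip, with finite nonzero limits at infinity. On the real line,

$$\tau_*^+\tau_*^-=(1+w(x))(1+w(-x)),\qquad w(x)=\frac{a(-x-i\pi/4)}{a(x+i\pi/4)}.$$

Hence $\log\tau_*=\sigma*\log(\tau_*^+\tau_*^-)$. The function $w$ is $\tanh^{2N'-1}x$ times a bounded factor, and $w(\pm\infty)=e^{\mp2\pi i\varrho}$. With $v=4Ne^{-2x}$, dominated convergence gives

$${\cal E}_0\to-\frac1{4\pi^2}\int_0^\infty\Big[\log(1+e^{-2\pi i\varrho-v})+\log(1+e^{2\pi i\varrho-v})\Big]dv=\frac{\varrho^2}2-\frac1{24}.$$

Now add particles and holes to the sea. The limiting levels with $M'$ particles are

$$\frac12\Big(M'-\frac{N'-1}2+\frac t\pi\Big)^2-\frac1{24}+k,\qquad k\ge0,$$

with one state for each partition of $k$. For $M'=M-2l$ this number is $h_l+k$. So (6.1) holds at this point.

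### 6.2 Continuation in the Parameters

*Proof of Theorem 2.* Join the point of Section 6.1 to the given real parameters by a straight segment in ${\cal K}$. Except at the final point, $\operatorname{Im}\theta\ne0$. Since

$$\operatorname{Im}h_l=\frac{\operatorname{Im}\theta\,\operatorname{Re}\varphi_l}{2\pi\lambda'},$$

the numbers $h_l+k$ are pairwise distinct there.

Fix an energy window at the final point. Choose $E$ so large that all the $h_l+k$ ending in this window have real part below $E-1$ along the whole segment. By Proposition 5, only finitely many pairs $(l,k)$ are relevant below $E$.

On a closed subsegment that omits the final point, surround these numbers by disjoint discs of a fixed small radius, moving with the parameters. For large $N$, no eigenvalue lies on their boundaries. Eigenvalues are continuous at fixed $N$, so the number in each disc is constant along the subsegment. It equals the value found in Section 6.1.

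On a sufficiently short final subsegment, apply the same argument to fixed discs around the distinct final values. The multiplicities of levels that merge are then added. This proves (6.1) for ${\cal E}$. The statement for ${\cal E}(u)$ follows from the last two assertions of Lemma 4. ∎

### 6.3 Kac Characters

*Proof of Theorem 1.* Apply Theorem 2 to each term of Lemma 1. Substituting (3.3) into (5.1), the widths $\rho_i$ cancel and

$$\varphi_l=\pi r-\lambda's,\qquad r=\sum_i\varepsilon_ir_i-(n-1)-2l.$$

Thus $h_l=\Delta_{r,s}-c/24$. The signed multiplicity of each $r\in\mathbb Z$ is the coefficient of $x^r$ in

$$\prod_i(x^{r_i}-x^{-r_i})\sum_{l\ge0}\binom{l+n-2}l\,x^{-(n-1)-2l}=\frac{\prod_i(x^{r_i}-x^{-r_i})}{(x-x^{-1})^{n-1}}.$$

Only finitely many terms contribute to any energy window. By (2.2), the labels $r$ and $-r$ occur with multiplicities $\pm{\cal N}^{\,r}_{r_1\dots r_n}$. By (2.1) they combine into $\chi_{r,s}$, which gives (2.4). ∎

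## 7 Examples of Fusion: Critical Percolation

Take $\lambda=\pi/3$ and put a seam with $\rho=2$ and $0<\xi<\pi/3$ on each side. Then (2.5) gives

$$Z_{(2,1)|(2,1)}=\chi_{1,1}+\chi_{3,1}=1+2q^2+2q^3+4q^4+\cdots,$$

$$Z_{(2,2)|(2,3)}=\chi_{1,2}+\chi_{1,4}+\chi_{3,2}+\chi_{3,4}=2+4q+5q^2+9q^3+\cdots.$$

These are the characters of the representations ${\cal R}^{1,0}_{2,1}$ and ${\cal R}^{1,1}_{2,3}$ of [3], which are conjectured there to have ranks 2 and 3. The label $r=3$ lies outside the columns reached by the construction of [1].

This model also shows why self-adjointness cannot be used. For $\xi=\pi/6$ and $N=2$, the Hamiltonian is $3e_0-e_1+3e_2$ up to a constant. On the three link states with two defects, its eigenvalues are $3$ and $1\pm i\sqrt2$. Reality of the rescaled low-lying levels in the limit $N\to\infty$ is part of the content of Theorem 1.

## 8 Discussion

We have shown that placing Kac boundary conditions together on a strip implements the $s\ell(2)\times s\ell(2)$ fusion rule on their characters. This agrees with the Verlinde-like rule of [5]. The proof is insensitive to the number of seams because only the $N$ bulk factors of the transfer matrix need to be unitary.

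Two questions remain open in this approach. The first is the range $\lambda>\pi/2$, where the spin-1 operator in Lemma 2 is no longer proportional to a unitary and the gluing in Lemma 6 changes. The second is the module structure. We have determined eigenvalues and algebraic multiplicities, but not Jordan cells or a limiting Virasoro action. In particular, we prove the characters of the rank-3 representations proposed in [3], but not their rank.

## Appendix A Evaluation of the Integral $I$

Here $\int_\alpha^{\alpha'}$ denotes integration with respect to $dz$ along $z=X+iy$, $\alpha\le y\le\alpha'$. We write $p_\alpha(z)=p(z+i\alpha)$ and $[p]=p_\pi-p$. Errors smaller than every power of $N$ are omitted.

**Separating the crossing of the real axis.** Let $p$ be (5.6) minus $2(M-R)z$, with the branch that agrees with $\ell$ in the middle of the segment. Up to a constant,

$$p=P+\omega,\qquad P=\psi-Nz+\mu z.$$

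Near $y=0$, equation (3.6) says that

$$\ell=p+\log(1+e^{[p]}),\qquad\ell_\pi=p_\pi+\log(1+e^{-[p]}),\qquad e^{[p]}=\frac{a(-z)Q(z+i\lambda)}{a(z)Q(z-i\lambda)}.$$

Since $\ell$ is periodic and $e^{[p](X)}>0$, the number $[p](X)$ is real. Also

$$[P]=i\pi\mu-4iN\arctan e^{-\gamma z}.$$

It follows that $[p](X)$ and $[P](X)$ are bounded, and that $\mu$ and $R$ are $O(\Lambda)$. Differentiating the expression for $e^{[p]}$ gives

$$[p]'=g'+p'_\lambda-p'_{\lambda'}+O(e^{-2X})\qquad\text{near }y=0.\tag{A.1}$$

Write $\ell$ as the periodic extension of $p|_{0<y<\pi}$ plus a remainder $\ell_0$. The remainder is concentrated near $y=0$. It equals $\log(1+e^{[p]})$ for $y>0$ and $\log(1+e^{-[p]})$ for $y<0$.

The term of $I$ quadratic in $\ell_0$ is negligible, because $\ell_0$ and its shift have disjoint supports. After an integration by parts and (A.1), the terms linear in $\ell_0$ are

$$-\int\ell_0\,d[p]+o(1)=-\operatorname{Li}_2(-e^{[p](X)})-\operatorname{Li}_2(-e^{-[p](X)})+o(1)=\frac{\pi^2}6+\frac12[p](X)^2+o(1).$$

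Principal branches apply, because $[p]$ has imaginary part $o(1)$ wherever its real part is bounded. The periodic extension of $p$ has a jump $-[p](X)$ at $y=0$. Including it, we get $I=\pi^2/6+{\cal S}[p]+o(1)$, where

$${\cal S}[p]=-\int_0^\pi p\,g'+\int_0^{\lambda'}p_\lambda\,p'+\int_0^\lambda p\,p'_{\lambda'}-[p](X)\,p_\lambda(X)+\frac12[p](X)^2.\tag{A.2}$$

This functional is unchanged when a constant is added to $p$.

**The contribution of $P$.** For $x>0$, the relations (5.2) give

$$g'+P'_\lambda-P'_{\lambda'}=J'=[P]',\qquad g'+P'_\lambda-P'_{-\lambda}=0,\qquad J'(z-i\lambda)=-J'(z).\tag{A.3}$$

Differentiating (A.2) with respect to $X$, with $P$ held fixed, gives

$$\partial_X{\cal S}[P]=[P]\big([P]'-g'-P'_\lambda+P'_{\lambda'}\big)=0.$$

We may therefore evaluate ${\cal S}[P]$ as $X\to\infty$. In this limit $g$ and $\psi-N(z-\log2)$ decay exponentially, and only the linear function $\mu z$ remains. Direct integration gives

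$${\cal S}[P]=-\pi\lambda'\mu^2.$$

**The contribution of $\omega$.** The terms of (A.2) quadratic in $\omega$ are $o(1)$. After integration by parts, the linear terms are

$$-\int_0^\pi\omega\,\big(g'+\bar P'_\lambda-\bar P'_{-\lambda}\big)+[P](X)\,\big([\omega]-\omega_\lambda+\omega_{\lambda'}\big)(X).$$

Here $\bar P'$ is the periodic extension of $P'|_{0<y<\pi}$. The second term is $o(1)$, since $[P](X)$ is bounded.

By (A.3), the bracket in the first term equals $J'(z)$ for $0<y<\lambda$, zero for $\lambda<y<\lambda'$, and $J'(z-i\pi)$ for $\lambda'<y<\pi$. The last relation in (A.3) then reduces the first term to

$$\int_0^\lambda(\omega_{\lambda'}-\omega)\,J'\,dz.$$

Finally, insert (5.7) and $J'=4\pi iN\lambda^{-1}e^{-\gamma z}(1+o(1))$, which is $O(\Lambda)$. The integral is $4\pi^2{\cal E}+o(1)$. This proves (5.8).

## References

1. P.A. Pearce, J. Rasmussen and J.-B. Zuber, *Logarithmic minimal models*, hep-th/0607232.
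2. J.L. Cardy, *Boundary conditions, fusion rules and the Verlinde formula*, Nucl. Phys. B324 (1989) 581.
3. J. Rasmussen and P.A. Pearce, *Fusion algebras of logarithmic minimal models*, arXiv:0707.3189.
4. P.A. Pearce, E. Tartaglia and R. Couvreur, *Kac boundary conditions of the logarithmic minimal models*, arXiv:1410.0103.
5. A. Morin-Duchesne, J. Rasmussen and D. Ridout, *Boundary algebras and Kac modules for logarithmic minimal models*, arXiv:1503.07584.
6. J. Dubail, J.L. Jacobsen and H. Saleur, *Conformal two-boundary loop model on the annulus*, arXiv:0812.2746.
7. P.A. Pearce and J. Rasmussen, J. Stat. Mech. (2007) P02015; P.A. Pearce, J. Rasmussen and S.P. Villani, J. Phys. A46 (2013) 175202.
8. A. Morin-Duchesne, A. Klümper and P.A. Pearce, *Conformal partition functions of critical percolation from $D_3$ Thermodynamic Bethe Ansatz equations*, arXiv:1701.08167.
9. A. Morin-Duchesne, J. Rasmussen, P. Ruelle and Y. Saint-Aubin, *On the reality of spectra of $U_q(sl_2)$-invariant XXZ Hamiltonians*, arXiv:1502.01859.
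10. K.K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, arXiv:1508.05741.
11. H. Duminil-Copin, K.K. Kozlowski, P. Lammers and I. Manolescu, arXiv:2603.06268; E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, arXiv:2610.07454.
12. D. Chernyak, A.M. Gainutdinov and H. Saleur, arXiv:2207.12772; D. Chernyak, A.M. Gainutdinov, J.L. Jacobsen and H. Saleur, arXiv:2212.09696.
13. A. Nichols, V. Rittenberg and J. de Gier, *One-boundary Temperley-Lieb algebras in the XXZ and loop models*, cond-mat/0411512.
14. A. Klümper, M.T. Batchelor and P.A. Pearce, J. Phys. A24 (1991) 3111; C. Destri and H.J. de Vega, Nucl. Phys. B438 (1995) 413.
15. E.K. Sklyanin, *Boundary conditions for integrable quantum systems*, J. Phys. A21 (1988) 2375.
16. L. Mezincescu and R.I. Nepomechie, *Fusion procedure for open chains*, J. Phys. A25 (1992) 2533; P.P. Kulish, N.Yu. Reshetikhin and E.K. Sklyanin, Lett. Math. Phys. 5 (1981) 393.
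17. Y. Wang, W.-L. Yang, J. Cao and K. Shi, *Off-Diagonal Bethe Ansatz for Exactly Solvable Models*, Springer (2015).
18. V. Pasquier and H. Saleur, Nucl. Phys. B330 (1990) 523; P.P. Kulish and E.K. Sklyanin, J. Phys. A24 (1991) L435.
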